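\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\llb}{[\![}
\newcommand{\rrb}{]\!]}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\ep}{e_{\perfd}}
\newcommand{\sg}{s_{\perfd}}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\li}{\lambda_\infty}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
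\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Watanabe--Yoshida bound in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m_d$ be the coefficient of $x^d$ in $\sec x+\tan x$. We prove that a singular complete local domain of mixed characteristic and dimension $d$, with perfect residue field, has perfectoid Hilbert--Kunz multiplicity at least $1+m_d$ and perfectoid signature at most $1-m_d$. Both constants are optimal. This is the mixed characteristic form of the characteristic-free bound conjectured by Watanabe and Yoshida. We also show that their finer bound, by the quadric of characteristic $p$, fails in mixed characteristic for every odd $p$ and every $d\ge 8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a complete local domain of characteristic $p>0$ and dimension $d$. Its Hilbert--Kunz multiplicity $\ehk(R)$ is a real number which is at least $1$, and it equals $1$ exactly when $R$ is regular \cite{WY00}. Since it need not be an integer, one may ask how close to $1$ it can be for a singular ring \cite{BE}. Write
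\[
\sec x+\tan x=\sum_{d\ge0}m_dx^d=1+x+\tfrac12x^2+\tfrac13x^3+\tfrac5{24}x^4+\cdots,
\]
and for odd $p$ let $Q_{p,d}=\ol{\mathbf F}_p\llb y_0,\dots,y_d\rrb/(y_0^2+\dots+y_d^2)$. Watanabe and Yoshida \cite[Conjecture 4.2]{WY05} conjectured that a singular $R$ satisfies
\begin{equation}\label{eq.WY}
\ehk(R)\ \ge\ \ehk(Q_{p,d})\ \ge\ 1+m_d .
\end{equation}
The last number is the limit of $\ehk(Q_{p,d})$ as $p\to\infty$, by a theorem of Gessel and Monsky \cite{GM}. The second inequality has been proved; see \cite{Tri,PSSY,Men}. The literature contains proofs of the first in low dimension (see \cite{WY05,AE} and the account in \cite{PSSY}) and for complete intersections \cite{ES,Cas}, and a much smaller gap for arbitrary rings \cite{AE}. A companion conjecture says that the quadric maximizes the $F$-signature among singular rings \cite[Conjecture 2.10]{JNSWY}; see \cite{Def} for complete intersections.

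Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} extended both invariants to mixed characteristic. Their \emph{perfectoid Hilbert--Kunz multiplicity} and \emph{perfectoid signature} satisfy $\ep(R)\ge1\ge\sg(R)$, and either equality characterizes regular rings \cite[Theorems A and E]{CLMST}. The problem of Watanabe and Yoshida therefore makes sense in mixed characteristic. We know of no published bound that separates these invariants from $1$ in terms of the dimension. Our main result gives the best possible one.

\begin{thmA}
Let $R$ be a complete Noetherian local domain of mixed characteristic $(0,p)$ and dimension $d$, with perfect residue field. If $R$ is not regular, then
\[
\ep(R)\ge 1+m_d\qquad\text{and}\qquad \sg(R)\le 1-m_d .
\]
\end{thmA}

The prime $2$ is allowed, and there is no hypothesis on ramification or depth. The invariants are defined using a Noether normalization, and our results hold for every choice of it. We do not need the independence of this choice, which is the subject of \cite{Ind}.

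Our second result shows that Theorem A is sharp, and that the first inequality of \eqref{eq.WY} does not carry over.

\begin{thmB}
Let $p$ be odd, let $d\ge2$, and let $R_{p,d}=W(\ol{\mathbf F}_p)\llb y_1,\dots,y_d\rrb/(p^2+y_1^2+\dots+y_d^2)$. Then $\sg(R_{p,d})=2-\ep(R_{p,d})$ and
\[
1+m_d\ \le\ \ep(R_{p,d})\ \le\ \ehk(Q_{p,d}).
\]
If $d\ge8$, the second inequality is strict.
\end{thmB}

Letting $p\to\infty$, we see that neither constant in Theorem A can be replaced by a better function of $d$. For $d=2,3$ one has $\ehk(Q_{p,d})=1+m_d$, so both bounds are attained for every odd $p$. We do not determine the exact minimum for a fixed $p$ when $d\ge4$.

To prove Theorem A, we find two arcs in $\Spec R\llb w\rrb$ whose limiting secant line lies in neither limiting tangent space. They give a quadratic equation which splits at $w=0$ and whose discriminant has a nondegenerate critical point along each arc. Thus two copies of $R$ deform to a scheme with two ordinary double points, even if $R$ itself has no deformations. This takes the place of the deformation to a quadric used by Enescu and Shimomoto \cite{ES} for complete intersections. The double points have residue characteristic zero. We estimate their contribution by a grading argument in the absolute integral closure, which produces the number $m_d$.

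Section \ref{sec.prelim} sets up a length function on the absolute integral closure. Theorem A is proved in Section \ref{sec.main} and Theorem B in Section \ref{sec.odp}.

\section{Preliminaries}\label{sec.prelim}

Throughout, $k$ is a perfect field of characteristic $p$, $W=W(k)$, and $q,q'$ denote powers of $p$. A hat denotes $p$-adic completion, $e(-)$ is the Hilbert--Samuel multiplicity, and $[S':S]$ is the degree of the extension of fraction fields.

\subsection{Perfectoid Hilbert--Kunz multiplicity and signature}

Let $A=W\llb x_2,\dots,x_n\rrb$ and $x_1=p$. Let $A_q=A[x_1^{1/q},\dots,x_n^{1/q}]$, and let $A_\infty$ be the $p$-adic completion of $\bigcup_qA_q$. Call an $A_\infty$-module \emph{torsion} if a power of $\fm_A$ kills it. Faltings' normalized length $\li$ is an additive function on torsion modules which commutes with directed unions. It sends $M\otimes_{A_q}A_\infty$ to $q^{-n}\ell(M)$ when $M$ has finite length \cite[\S2.2]{CLMST}. For a finite $A$-algebra $S$ we put $S_\infty=(S\otimes_AA_\infty)_\perfd$.

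\begin{definition}[\cite{CLMST}]
Let $(R,\fm,k)$ be a domain which is a finite extension of $A$, and let $J$ be $\fm$-primary. Let $I_\infty$ be the ideal of those $b\in R_\infty$ with $\psi(b)\in\fm$ for all $\psi\in\Hom_R(R_\infty,R)$. Then
\[
\ep(J)=\li(R_\infty/JR_\infty),\qquad \ep(R)=\ep(\fm),\qquad \sg(R)=\li(R_\infty/I_\infty).
\]
\end{definition}

We use the following results. Here $E$ is a perfectoid ring and $g\in E$. The word ``almost'' refers to the kernel $(g)_\perfd$ of the surjection $E\to(E/g)_\perfd$.
\begin{enumerate}[label=(P\arabic*)]
\item For an integral $E$-algebra $S$, the ring $S_\perfd$ is the initial perfectoid $S$-algebra \cite[Corollary 8.14, Theorem 10.11]{BS}. Perfectoid rings are reduced, and are stable under $p$-completed tensor products and filtered colimits. Hence perfectoidization commutes with these operations.
\item If $S$ is finite and finitely presented over $E$, and \'etale after inverting $g$, then $S_\perfd/p^N$ is almost finite projective and almost unramified over $E/p^N$ \cite[Theorem 10.9]{BS}.
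\item If a map $S\to S'$ of integral $E$-algebras is an isomorphism after inverting $g$, then $S_\perfd/p^N\to S'_\perfd/p^N$ is an almost isomorphism \cite[Corollary 8.12]{BS}.
\item We have $\ep(R)\ge1$, and $\ep(J)=e(J)$ if $J$ is a parameter ideal. If $\sg(R)>0$, then $R\to R^+$ is pure, so $R$ is normal \cite[Theorems B and E, and \S4]{CLMST}.
\end{enumerate}

Statements like those in the next lemma underlie the transformation rules of \cite{CLMST,CFM}. We include a proof of the form we need.

\begin{lemma}\label{lem.basic}
\leavevmode
\begin{enumerate}
\item Let $\mu$ be a $[0,\infty]$-valued additive function on $A_\infty/\fm_A^NA_\infty$-modules which commutes with directed unions. If $\rho=\mu(A_\infty/\fm_AA_\infty)$ is finite and positive, then $\mu=\rho\li$.
\item Let $0\ne g\in A$. A torsion module killed by $(g)_\perfd$ has normalized length zero.
\item Let $k=\ol k$, let $A\subseteq S\subseteq S'$ be finite extensions of domains, and let $M$ be a torsion $S_\infty$-module. Then $\li(M\otimes_{S_\infty}S'_\infty)=[S':S]\,\li(M)$.
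\end{enumerate}
\end{lemma}

\begin{proof}
(i) Every finitely presented module has a finite filtration by copies of $A_\infty/(x_1^{1/q},\dots,x_n^{1/q})$ for some $q$, and $A_\infty/\fm_AA_\infty$ needs $q^n$ copies. So the formula holds for finitely presented modules. Their finitely generated submodules are finitely presented, because the tower $(A_q)$ is flat. The formula follows in turn for their submodules, for their quotients, and for all modules.

(ii) The surjection $A_\infty\to A_\infty/(g)_\perfd$ of perfectoid rings is not an isomorphism, so its tilt kills some $f\ne0$. Then $(f^{1/q})^\sharp\in(g)_\perfd$ for all $q$. View $f$ as a series in the $x_i^{1/p^\infty}$ over $k$. It has finitely many terms below any given degree; let $x^\alpha$ be the least one in the degree-lexicographic order. Passing to initial ideals in $A_\infty/\fm_AA_\infty=k[x^{1/p^\infty}]/(x)$ shows that the quotient by $f^{1/q}$ has normalized length at most $|\alpha|/q$. Hence $A_\infty/(\fm_A,(g)_\perfd)$ has normalized length zero. Every finitely generated submodule of the given module is filtered by quotients of this ring.

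(iii) Suppose first that $S=A$. By (P2) and (ii), the function $M\mapsto\li(M\otimes S'_\infty)$ is additive and commutes with directed unions. By (P4), part (i) applies with $\rho=e(\fm_AS')=[S':A]$.

In general, choose a finite normal domain $S''\supseteq S'$ which is generically Galois over $A$. Let $H$ be $S$ or $S'$. The map $H\otimes_AS''\to\prod_\sigma S''$, indexed by the $A$-embeddings $\sigma\colon H\to S''$, is generically an isomorphism. By (P1), (P3), (ii) and the first case,
\[
[S'':A]\,\li(L)=\sum_\sigma\li(L\otimes_{H_\infty,\sigma}S''_\infty)
\]
for every torsion $H_\infty$-module $L$. Apply this to $M$ and to $M\otimes_{S_\infty}S'_\infty$, and note that each embedding of $S$ has $[S':S]$ extensions to $S'$.
\end{proof}

\begin{lemma}\label{lem.variable}
Let $A'=W(\ol k)\llb x_2,\dots,x_n,w\rrb$ and $T=R\otimes_AA'$, with maximal ideal $\fM=(\fm,w)$. Form $T_\infty$ and its normalized lengths with respect to $A'$. Then $\li(T_\infty/\fM T_\infty)=\ep(R)$. Moreover, if $I$ is $\fM$-primary and $a\in T\setminus I$, then
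\[
\li(a\cdot T_\infty/IT_\infty)\ge\sg(R).
\]
\end{lemma}

\begin{proof}
By (P1), $T_\infty/IT_\infty=\bigoplus_\alpha(R_\infty\otimes_RT/I)\,w^\alpha$, where $\alpha$ runs over $\Z[1/p]\cap[0,1)$. For an $A_\infty$-module $M$ killed by $\fm_A$, put $M'=M\otimes_k\ol k[w^{1/p^\infty}]/(w)$. Lemma \ref{lem.basic}(i) gives $\li(M')=\li(M)$. Since $T_\infty/\fM T_\infty=(R_\infty/\fm R_\infty)'$, the first claim follows.

Suppose that $a$ kills $b=\sum b_\alpha w^\alpha\in T_\infty/IT_\infty$. For every $\psi\in\Hom_R(R_\infty,R)$, the element $(\psi\otimes1)(b_\alpha)\in T/I$ is killed by $a$, so it is not a unit. The reductions of the maps $\psi$ separate the points of $R_\infty/I_\infty$. Hence $b$ maps to zero in $(R_\infty/I_\infty)'$. Thus $a\cdot T_\infty/IT_\infty$ surjects onto $(R_\infty/I_\infty)'$.
\end{proof}

\subsection{Lengths in the absolute integral closure}

For the rest of this section $k=\ol k$, $D$ is a domain which is a finite extension of $A$, and $B=D^+$ is its absolute integral closure. The letters $S,S'$ denote finite extensions of $D$ inside $B$. An ideal of $B$ is \emph{open} if it contains a power of $\fm_D$. We often write $B/J$ for $B/JB$. For an open ideal $I$, define
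\[
\lambda(B/I)=\inf_S\frac{\li\big(S_\infty/(I\cap S)S_\infty\big)}{[S:D]} .
\]
By Lemma \ref{lem.basic}(iii), the quotient on the right does not increase when $S$ grows.

\begin{proposition}\label{prop.length}
Let $I$ be an open ideal.
\begin{enumerate}
\item If $I=JB$ for an ideal $J\subseteq S$, then $\lambda(B/I)=\li(S_\infty/JS_\infty)/[S:D]$. If $J$ is a parameter ideal, this equals $e(J)/[S:D]$.
\item If $I$ is a directed union of open ideals $I_\alpha$, then $\lambda(B/I)=\inf\lambda(B/I_\alpha)$.
\item If $0\ne g\in B$, then $\lambda(B/(I,g^{1/q}))\to0$ as $q\to\infty$.
\item For $a\in B$ we have $\lambda(B/I)=\lambda(B/(I,a))+\lambda(B/(I:a))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $S'\supseteq S$, the ideals $JB\cap S'$ and $J$ generate the same ideal in some larger finite extension. So (i) follows from Lemma \ref{lem.basic}(iii) and (P4). Part (ii) holds because each $I\cap S$ is finitely generated. For (iii), we may assume that $g$ is not a unit. Extend it to a system of parameters $g,y_2,\dots,y_n$ of some $S$ with $y_i\in I$. By (i), $\lambda(B/(g^{1/q},y))=q^{-1}\lambda(B/(g,y))$.

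For (iv), by (ii) we may assume that $I=JB$ with $J\subseteq S$ and $a\in S$. Put $\kappa=\lambda(B/I)-\lambda(B/(I,a))$. By (i), for every $S'\supseteq S$,
\[
\li\big(S'_\infty/(JS'_\infty:a)\big)=\kappa\,[S':D].
\]
Any finitely many elements of $I:a$ lie in $JS':a$ for large $S'$. Hence $\kappa\le\lambda(B/(I:a))$.

For the converse, choose $N$ with $p^N\in J$. By (P1),
\[
\mathcal B:=\varinjlim_{S'}S'_\infty/p^N=\varinjlim_q\,(\widehat B\otimes_AA_q)_\perfd/p^N .
\]
The ring $\widehat B$ is perfectoid, and $A_q$ is \'etale over $A$ away from $\varpi=x_1\cdots x_n$. By (P2), $\mathcal B$ is almost flat over $B/p^N$. Therefore $\eta\,(I\mathcal B:a)\subseteq(I:a)\mathcal B$ for every $\eta=\varpi^{1/q}\in B$.

Given $\epsilon>0$, choose a finitely generated ideal $K$ with $JS_\infty\subseteq K\subseteq(JS_\infty:a)$ and $\li(S_\infty/K)\le(\kappa+\epsilon)[S:D]$. For large $S'$ we have $\eta KS'_\infty\subseteq LS'_\infty$, where $L=(I:a)\cap S'\supseteq J$. Thus
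\[
\li(S'_\infty/LS'_\infty)\le\li(S'_\infty/(J,\eta)S'_\infty)+\li(S'_\infty/KS'_\infty).
\]
By Lemma \ref{lem.basic}(iii), this gives $\lambda(B/(I:a))\le\lambda(B/(I,\eta))+\kappa+\epsilon$. Now use (iii).
\end{proof}

For open ideals $I\subseteq I'$ put $\lambda(I'/I)=\lambda(B/I)-\lambda(B/I')$. This depends only on the isomorphism class of the module $I'/I$. Indeed, (ii) reduces us to finitely generated modules, and (iv) computes the length of those from a filtration with cyclic quotients. So $\lambda$ is an additive function on subquotients of the rings $B/I$. We will freely use the following consequences, where $M$ is a subquotient of $B/I$.
\begin{enumerate}[label=(L\arabic*)]
\item $\lambda(B/(I,ab))\le\lambda(B/(I,a))+\lambda(B/(I,b))$.
\item $\lambda(M/cM)=\lambda(0:_Mc)\le\lambda(B/(I,c))$ for all $c\in B$. The inequality holds because the first quantity cannot increase on passing to a quotient, and the second cannot increase on passing to a submodule.
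\item If for each $m\in M$ there is a nonzero $g\in B$ with $g^{1/q}m=0$ for all $q$, then $\lambda(M)=0$.
\end{enumerate}

\subsection{Ideal containments}

We need two theorems about $B$.
\begin{enumerate}[label=(B\arabic*)]
\item The ring $\widehat B$ is a balanced big Cohen--Macaulay algebra \cite{Bha}, \cite[Corollary 2.10]{BMP}. In particular, it is flat over any complete regular local ring whose absolute integral closure is $B$.
\item If $J\subseteq B$ is generated by $r$ elements and $b$ is integral over $J^{r+i-1}$ with $i\ge1$, then $b\in J^i+p^NB$ for all $N$. This Brian\c con--Skoda theorem is proved in \cite{RS}, extending \cite{Hei}.
\end{enumerate}
The next lemma lets us replace a root of a quadratic equation by a root of a nearby one.

\begin{lemma}\label{lem.perturb}
Let $I$ be open, and let $z,u,v\in B$ satisfy $u+v\in I$ and $((z-u)(z-v))^{1/q}\in I$. Then
\[
\big|\lambda(B/(I,z))-\lambda(B/(I,u))\big|\le\lambda\big(B/(I,(u-v)^{2/q})\big).
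\]
\end{lemma}

\begin{proof}
Put $\alpha=(z-u)^{1/q}$ and $\beta=(z-v)^{1/q}$, so that $\alpha\beta\in I$. Modulo $I$ we have $(z-u)\beta=0$ and $(z+u)\alpha=(z-v)\alpha=0$. Hence the cyclic modules $(I,z,u)/(I,z)$ and $(I,z,u)/(I,u)$ are killed by $(I,\alpha,\beta)$. Since $u-v=\beta^q-\alpha^q$, the element $(u-v)^{2/q}$ is integral over $(\alpha,\beta)^2$. It lies in $(I,\alpha,\beta)$ by (B2). So both modules have length at most the stated bound.
\end{proof}

\section{The bound for arbitrary singularities}\label{sec.main}

\subsection{Double points along an arc}

For $s\in\Q$ put $V(s)=\vol\{t\in[0,1]^d: t_1+\dots+t_d\ge s\}$. Alternating sums of volumes of slabs of the cube also govern the limit in \cite{GM}.

\begin{lemma}\label{lem.volume}
For $d\ge1$ we have $\sum_{s\in\frac{d+1}2+2\Z}\big(V(s)-V(s+1)\big)=\frac{1-m_d}2$. In particular $m_d\le1$.
\end{lemma}

\begin{proof}
Let $U$ be a sum of $d$ independent uniform variables on $[-\frac12,\frac12]$. The sum in question is the probability that $\cos\pi U<0$. We have
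\[
\operatorname{sgn}\cos\pi U=\frac4\pi\sum_{i\ge0}\frac{(-1)^i}{2i+1}\cos\big((2i+1)\pi U\big),
\qquad
\mathbf E\cos\big((2i+1)\pi U\big)=\Big(\frac{2(-1)^i}{(2i+1)\pi}\Big)^d ,
\]
and the partial sums of the Fourier series are uniformly bounded. So the expectation of $\operatorname{sgn}\cos\pi U$ is $2\sum_{i\ge0}\big(\frac{2(-1)^i}{(2i+1)\pi}\big)^{d+1}$. This is the classical partial fraction formula for $m_d$; see \cite{Sta}.
\end{proof}

We use a graded absolute integral closure, as in \cite{HH}. Let $L$ be an algebraic closure of the field $\Frac(W)(X_2/X_1,\dots,X_d/X_1)$. Let $G$ be the integral closure of $W[X]=W[X_1,\dots,X_d]$ in the graded ring $\bigoplus_{s\in\Q}L\,X_1^s$. Then $G$ is a normal $\Q_{\ge0}$-graded domain in which homogeneous elements have $p$-th roots. Hence Frobenius $G/p^{1/p}\to G/p$ is bijective, and $\widehat G$ is perfectoid. Fix a graded subring $C=W[p^{1/p^\infty},X^{1/p^\infty}]$ of $G$.

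In this subsection $k=\ol k$, and $D=T$ has dimension $d+1\ge2$. Suppose that $p,\xi_1,\dots,\xi_d$ is a system of parameters of a finite extension of $T$ in $B=T^+$. Then $X_i\mapsto\xi_i$ extends to an embedding $G\subseteq B$. By (B1), applied to the rings $W[p^{1/q}]\llb\xi^{1/q}\rrb$, the ring $B/p^N$ is flat over $C/p^N$. We need to know that it is almost flat over $G/p^N$.

\begin{lemma}\label{lem.flat}
Suppose that $\sum_if_ib_i=0$ in $B/p^N$, with $f_i\in G$. Then there is $0\ne\gamma\in B$ such that, for every $q$, the vector $(\gamma^{1/q}b_i)_i$ is a $B$-linear combination of relations on the $f_i$ in $G/p^N$.
\end{lemma}

\begin{proof}
The finite $W[X]$-algebra $H\subseteq G$ generated by the $f_i$ is \'etale after inverting some nonzero $\gamma\in W[X]$. The ring $(H\otimes_{W[X]}\widehat C)_\perfd$ maps to $\widehat G$, and modulo $p^N$ it is almost unramified over $C/p^N$ by (P2). So for each $\eta\in(\gamma)_\perfd\subseteq\widehat C$ there is an element $\varepsilon\in(G\otimes_CG)/p^N$ which maps to $\eta$ under multiplication and is killed by every $f_i\otimes1-1\otimes f_i$. In $(G\otimes_CB)/p^N$ we get
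\[
\sum_i(f_i\otimes1)\,\varepsilon\,(1\otimes b_i)=\varepsilon\cdot\Big(1\otimes\sum_if_ib_i\Big)=0 .
\]
This module is flat over $G/p^N$, so $(\varepsilon(1\otimes b_i))_i$ is a combination of relations in $G/p^N$. Applying the multiplication map to $B/p^N$ shows the same for $(\eta b_i)_i$. Finally, $\widehat B\,\widehat\otimes_{\widehat C}\,\widehat C/(\gamma)_\perfd$ is perfectoid and hence reduced. Therefore $\gamma^{1/q}\in(\gamma)_\perfd\cdot B/p^N$.
\end{proof}

If $T_P$ is regular, we call $g\in T$ \emph{nondegenerate at $P$} when $g\in P^2T_P$ and its class in $P^2T_P/P^3T_P$ is a nondegenerate quadratic form.

\begin{proposition}\label{prop.double}
Let $P\subseteq T$ be a prime such that $p\notin P$, the ring $T_P$ is regular, and $T/P$ is a discrete valuation ring. Let $w\in T$ map to a uniformizer of $T/P$, and let $g$ be nondegenerate at $P$. Then, as $N\to\infty$,
\[
\lambda(B/(P,w^N))=N+O(1)\qquad\text{and}\qquad\lambda(B/(P,w^N,g^{1/2}))\ge\frac{1+m_d}2\,N-o(N).
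\]
\end{proposition}

\begin{proof}
Let $e_0$ be the valuation of $p$ in $T/P$. Both lengths are monotone in $N$, and $(P,p^N)=(P,w^{e_0N})$. So it suffices to study $\ol B=B/(P,p^N)$. Implied constants may depend on everything except $N$.

\smallskip
\emph{Step 1: coordinates.} Since $2$ is invertible in $T_P$, we can diagonalize $g$ there. Clearing denominators gives $bg=\sum_{i=1}^da_iy_i^2$, where $b,a_i\in T\setminus P$ and the $y_i\in P$ generate $PT_P$. Fix $q\ge p$, and let $M$ be $q$ times the number of generators of $P$. The only prime containing both $P$ and $p$ is the maximal ideal. By prime avoidance we can therefore choose $a_i'\equiv a_i$ and $y_i'\equiv y_i$ modulo $P^M$ so that $p$ and the elements $t_i=a_i'y_i'$ form a system of parameters. Put
\[
\xi_i=(a_i')^{1/2}y_i',\qquad \zeta=(\xi_1^2+\dots+\xi_d^2)^{1/2}.
\]
Then $\zeta^2-bg\in P^M$, and $p,\xi$ is a system of parameters. Embed $G$ in $B$ as above, so that $\zeta\in G$ is homogeneous of degree $1$. The $t_i$ generate $PT_P$, so there is $c\in T\setminus P$ with $cP\subseteq(t)$. After multiplying $c$ by an element of $T$, we have
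\[
cP\subseteq(t)T\subseteq(\xi)B\subseteq PB\qquad\text{and}\qquad c\equiv p^j\bmod P\quad\text{for some }j\ge1 .
\]
By (L2), every subquotient of $\ol B$ that is killed by $c$ has length $O(1)$.

\smallskip
\emph{Step 2: $\lambda(\ol B)=e_0N+O(1)$.} For $N>j$ let $h_N=cp^{N-j}+p^j-c$. It is congruent to $p^N$ modulo $P$ and to $p^j$ modulo $c$. Every minimal prime of $(t)$ other than $P$ contains $c$. So $t,h_N$ is a system of parameters, and the associativity formula gives $e(t,h_N)=e_0N+O(1)$. This is $\lambda(B/(t,h_N))$ by Proposition \ref{prop.length}(i). The kernel of $B/(t,h_N)\to\ol B$ is killed by $c$, so by (L2) its length is at most $\lambda(B/(t,c,p^j))$. This proves the first assertion.

\smallskip
\emph{Step 3: the filtration $F^s=G_{\ge s}\ol B$ satisfies $\lambda(F^s)=V(s)\,e_0N+o(N)$.} Fix $q'$ and let $\fa=(\xi_1^{1/q'},\dots,\xi_d^{1/q'})$. A homogeneous equation of integral dependence over $W[X]$ shows that $G_{\ge s}$ is integral over $\fa^{\lfloor q's\rfloor}$. By (B2),
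\begin{equation}\label{eq.sandwich}
\fa^{\lceil q's\rceil}\ol B\subseteq F^s\subseteq\fa^{\lfloor q's\rfloor-d+1}\ol B,
\end{equation}
where nonpositive powers mean the unit ideal. In particular $F^s=\ol B$ for $s\le0$ and $F^s=0$ for $s\ge d$.

List the monomials $\xi^{\alpha/q'}$ with $0\le\alpha_i<q'$ in order of degree. They define a filtration of $B/(\xi,p^N)$. By flatness over $C/p^N$, every successive quotient is $B/(\fa,p^N)$. The successive quotients of the induced filtration of $\ol B$ are therefore of the form $B/I_\alpha$, with $(\fa,P,p^N)\subseteq I_\alpha$ and $cI_\alpha\subseteq(\fa,p^N)$. So they all have length $\lambda(B/(\fa,P,p^N))+O(1)$. By Step 2,
\[
\lambda(\fa^i\ol B)=e_0N\,(q')^{-d}\,\#\{\alpha:|\alpha|\ge i\}+O(1).
\]
Use \eqref{eq.sandwich}, let $N\to\infty$, and then let $q'\to\infty$.

\smallskip
\emph{Step 4: $H_s=(\zeta\ol B\cap F^{s+1})/\zeta F^s$ has length $O(1)$.} Suppose that $\beta\in B$ and that $\zeta\beta$ maps into $F^{s+1}$. Multiplying by $c$ gives a relation
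\[
\zeta\cdot c\beta+\sum_i\xi_i\beta_i+\sum_lf_l\beta_l'=0\quad\text{in }B/p^N,
\]
with $f_l\in G$ homogeneous of degree at least $s+1$. Every relation on $\zeta,\xi_i,f_l$ in $G/p^N$ is a sum of homogeneous relations $\zeta r+\sum\xi_ir_i+\sum f_lr_l'=0$. If such a relation has degree at least $s+1$, then $r\in G_{\ge s}$. If it has smaller degree, then all $r_l'$ vanish and $\zeta r=0$ in $\ol B$. In both cases $\zeta r\in\zeta F^s$. By Lemma \ref{lem.flat} there is $\gamma\ne0$ with $\gamma^{1/q'}c\,\zeta\beta\in\zeta F^s$ for all $q'$. Hence $\lambda(cH_s)=0$ by (L3), while $\lambda(H_s/cH_s)=O(1)$ by Step 1.

\smallskip
\emph{Step 5: the image of $\zeta$.} Put $\rho(s)=\lambda(\zeta F^s)$. Multiplication by $\zeta$ gives a surjection $F^s/F^{s+1}\to\zeta F^s/\zeta F^{s+1}$. Since $\zeta^2=0$ in $\ol B$, its kernel contains $\zeta F^{s-1}/(\zeta F^{s-1}\cap F^{s+1})$. By Step 4 this module has length at least $\rho(s-1)-\rho(s)-O(1)$. Thus
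\[
\lambda(F^s)-\lambda(F^{s+1})\ge\rho(s-1)-\rho(s+1)-O(1).
\]
Sum over the $s\in\frac{d+1}2+2\Z$ with $-2\le s\le d+2$. The right side telescopes to $\lambda(\zeta\ol B)-O(1)$. By Step 3 and Lemma \ref{lem.volume}, $\lambda(\zeta\ol B)\le\frac{1-m_d}2e_0N+o(N)$. With Step 2 we obtain
\[
\lambda(\ol B/\zeta\ol B)\ge\tfrac{1+m_d}2\,e_0N-o(N).
\]

\emph{Step 6: from $\zeta$ to $g^{1/2}$.} Let $u=(bg)^{1/2}$. Since $(\zeta-u)(\zeta+u)\in P^M$, its $q$-th root lies in $(P,p^N)B$ by (B2) and the choice of $M$. Lemma \ref{lem.perturb}, with $v=-u$, and (L1) give
\[
\lambda(\ol B/u\ol B)\ge\lambda(\ol B/\zeta\ol B)-N\,\lambda\big(B/(P,p,(4bg)^{1/q})\big).
\]
The ideal $(P,b^{1/2})$ is open, so $\lambda(\ol B/g^{1/2}\ol B)\ge\lambda(\ol B/u\ol B)-O(1)$ by (L1). Divide by $N$ and let $N\to\infty$. Since $bg$ does not depend on $q$, we finish by letting $q\to\infty$ and using Proposition \ref{prop.length}(iii).
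\end{proof}

\subsection{Two arcs through a singular point}

In this subsection $k=\ol k$, and $R\supseteq A$ is a non-regular domain of dimension $d$, finite over $A$. Let $T=R\llb w\rrb$, with maximal ideal $\fM$. Fix a nonzero $h\in pA$ such that $R[1/h]$ is \'etale over $A[1/h]$. Then $T[1/h]$ is regular.

An \emph{arc} is a prime $P\subseteq T$ with $h\notin P$ and $P+(w)=\fM$. Thus $T/P$ is a discrete valuation ring with uniformizer $w$, and $T_P$ is regular of dimension $d$. The module $P/P^{(2)}$ is free of rank $d$ over $T/P$.

A \emph{substitution} is a continuous $R$-algebra map $T\to T$ which sends $w$ to $w^m$ times a unit of $W\llb w\rrb$, for some $m\ge1$. It is finite and free, and it extends arcs to arcs. Let $T\to\mathcal O$ be a local map to a complete discrete valuation ring with residue field $k$, and suppose that it does not kill $wh$. Expand the image of $w$ as a series in a uniformizer $\pi$ with Teichm\"uller coefficients. This series defines a substitution. Our map is this substitution followed by the surjection $T\to\mathcal O$ with $w\mapsto\pi$, whose kernel is an arc. In particular, arcs exist.

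\begin{proposition}\label{prop.arcs}
There are arcs $P_1,P_2$, an integer $r\ge1$, and elements $u\in P_2^{(2)}$ and $v\in P_1^{(2)}$, such that
\[
P_1+P_2=(P_1,w^r)=(P_2,w^r),\qquad u\equiv w^r\bmod P_1,\qquad v\equiv w^r\bmod P_2 .
\]
\end{proposition}

\begin{proof}
We dilate along one arc, as in N\'eron's smoothening process, just until it passes through a smooth point.

We use the following criterion, in the spirit of \cite{CN}. Let $O$ be an excellent local domain with residue field $k$. Let $Q$ be a prime such that $O/Q$ is a discrete valuation ring with uniformizer $w$ and $O_Q$ is regular of dimension $d$. \emph{If $Q$ has analytic spread at most $d$, then $O$ and $O/w$ are regular.} Indeed, if $(t_1,\dots,t_d)$ is a reduction of $Q$, then $e(t,w)=e(QO_Q)=1$ by the associativity formula. So $O$ is regular by Nagata's theorem, and $w$ is not in the square of its maximal ideal.

\smallskip
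\emph{Step 1: the dilatation.} Take an arc $P=(f_1,\dots,f_n)$. Since $R$ is not regular, the criterion shows that the closed fiber $\mathcal F\subseteq\mathbf P^{n-1}_k$ of the blowup of $P$ has dimension $d$. Let $\mathcal V$ be the set of valuations of $\Frac T$ whose center on the blowup is a $d$-dimensional component of $\mathcal F$. They correspond to prime divisors on the normalized blowup, so $\mathcal V$ is a finite nonempty set of discrete valuations. Put
\[
r=\max_{\nu\in\mathcal V}\ \nu(P)/\nu(w)\in\Q_{>0}.
\]
A substitution leaves $\mathcal F$ unchanged, replaces $\mathcal V$ by the set of extensions of its members, and multiplies $r$ by $m$. So we may assume that $r\in\Z$. Let
\[
\fb=(P,w^r),\qquad T'=T[P/w^r],\qquad Y=\Spec T'/wT' .
\]
The functions $f_i/w^r$ embed $Y$ in $\mathbf A^n_k$, and $Y$ contains the origin $o$. By flatness, further substitutions change $Y$ only by a homothety. If $Y$ is smooth of dimension $d$ at a closed point $y$, we write $\mathbf T_y\subseteq\mathbf A^n_k$ for the embedded tangent space.

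We claim that $Y$ is smooth of dimension $d$ at $o$. Otherwise, by the criterion, $(P/w^r)T'_o$ has analytic spread $d+1$. Then some valuation $\nu$ centered at $o$ has a $d$-dimensional center in $\mathbf P^{n-1}_k$. It belongs to $\mathcal V$ and satisfies $\nu(P)>r\nu(w)$, a contradiction.

We also claim that some closed point $y_1\in Y$ lies outside $\mathbf T_o$. Take $\nu\in\mathcal V$ with $\nu(P)=r\nu(w)$. It has a center on $Y$ other than $o$, and the projection of this center from $o$ to $\mathbf P^{n-1}_k$ has dimension $d$. The projection of $\mathbf T_o$ has dimension $d-1$, which proves the claim.

\smallskip
\emph{Step 2: tangent spaces of arcs.} Say that an arc $Q$ \emph{passes through} $y\in Y$ if $T\to T/Q$ extends to a local map $T'_y\to T/Q$. Then $\fb\subseteq(Q,w^r)$, and equality holds because both ideals have colength $r$. Consider the affine-linear functions on $\mathbf A^n_k$ whose restriction to $Y$ is $f/w^r$ for some $f\in Q^{(2)}$. Let $\Lambda_Q$ be their common zero set. Since $\fb/Q^{(2)}$ is generated by $d+1$ elements, these functions form a subspace of codimension at most $d+1$. So $\Lambda_Q$ is an affine subspace through $y$ of dimension at most $d$.

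If $Y$ is smooth of dimension $d$ at $y$, then $\Lambda_Q=\mathbf T_y$. Indeed, $T'_y$ is then regular, and the kernel of $T'_y\to T/Q$ is generated by part of a regular system of parameters. Its symbolic square equals its square. So for $f\in Q^{(2)}$, the function $f/w^r$ vanishes to order two at $y$.

Moreover, some arc passes through each such smooth point $y$. To see this, take regular parameters $w,t_1,\dots,t_d$ of $T'_y$. By unique factorization we can successively choose $a_i\ge1$ so that $h$ is nonzero modulo $(t_1-w^{a_1},\dots,t_i-w^{a_i})$. For $i=d$ the quotient is a discrete valuation ring with uniformizer $w$ and residue field $k$. The complete ring $T$ surjects onto it.

\smallskip
\emph{Step 3: the two arcs.} Choose a one-dimensional domain quotient of $T'_{y_1}$ in which $wh\ne0$, and dominate it by a complete discrete valuation ring with residue field $k$. After a substitution, we obtain an arc $P_1$ through $y_1$. The space $\Lambda_{P_1}$ has dimension at most $d$ and contains $y_1\notin\mathbf T_o$. So it does not contain $\mathbf T_o$, and hence contains no neighborhood of $o$ in $Y$. The condition $y_1\notin\mathbf T_y$ is open in $y$ and holds at $o$. We can therefore choose a smooth closed point $y_2$ near $o$ with
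\[
y_2\notin\Lambda_{P_1}\qquad\text{and}\qquad y_1\notin\mathbf T_{y_2}.
\]
Let $P_2$ be an arc through $y_2$. By Step 2 there are $v\in P_1^{(2)}$ and $u\in P_2^{(2)}$ such that $v/w^r$ is nonzero at $y_2$ and $u/w^r$ is nonzero at $y_1$. Multiplying by units of $T$ gives the two congruences. Finally, $\fb=(P_1,u)\subseteq P_1+P_2\subseteq\fb$.
\end{proof}

\subsection{Proof of Theorem A}

Let $T$ be as in Lemma \ref{lem.variable}. It is reduced and torsion-free over $A'$, and $T=R'\llb w\rrb$, where $R'$ is the completed strict henselization of $R$. Suppose that $T$ is not a domain. Then $R$ is not normal, so $\sg(R)=0$ by (P4). By (P3) and Lemma \ref{lem.basic}(ii), $\ep(R)$ is the sum of the numbers $\ep(T/\mathfrak p)$ over the minimal primes $\mathfrak p$. So $\ep(R)\ge2\ge1+m_d$, and we are done in this case.

Assume now that $T$ is a domain. Use the length $\lambda$ on $B=T^+$, with $D=T$. Apply Proposition \ref{prop.arcs} to the non-regular ring $R'$, and put $J=P_1\cap P_2$. Then $P_2/J\cong(P_1+P_2)/P_1$ is free of rank one over $T/P_1$, with generator $u$. It follows that
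\begin{equation}\label{eq.J}
P_2=(J,u),\qquad \fM=(J,w,u),\qquad \ell(T/(J,w))=2,
\end{equation}
and $w$ is a nonzerodivisor on $T/J$. In particular $u\notin(J,w)$ and $\fM^2\subseteq(J,w)$.

Let $u_0,v_0\in R'$ be the constant terms of $u,v$. After adding an element of $J^2$ to $u$, we may assume that $u_0\ne v_0$. Then
\[
\epsilon_q:=\lambda\big(B/(\fM^2,(u_0-v_0)^{2/q})\big)\longrightarrow0\quad\text{as }q\to\infty.
\]
Fix $q$ and apply the substitution $w\mapsto w^q$ to $P_1,P_2,u,v$. This preserves all the properties above and does not change $u_0,v_0$. So we may assume that $r\ge q$, and that $u\equiv u_0$ and $v\equiv v_0$ modulo $w^q$.

\smallskip
\emph{The quadratic equation.} The element $l=u+v-w^r$ lies in $J$, and $uv\in P_1^{(2)}\cap P_2^{(2)}$. Choose $\theta\in J^2$ which is nondegenerate at both arcs. For instance, take $\theta=\sum_{i=1}^2c_i^2\sum_jt_{ij}^2$, where $c_i\in P_{3-i}^2\setminus P_i$ and $t_{i1},\dots,t_{id}\in P_i$ generate $P_iT_{P_i}$. For all but finitely many $a\in\Z$, the element
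\[
g=l^2-4(uv+aw^r\theta)
\]
is nondegenerate at both arcs. Fix such an $a$, and let $z\in B$ be a root of $z^2-lz+uv+aw^r\theta$. Then
\[
(2z-l)^2=g\qquad\text{and}\qquad(z-u)(z-v)=-w^r(z+a\theta).
\]
The second identity shows that $(z-u_0)(z-v_0)\in w^qB$. Also $u_0+v_0\in(J,w)$. So Lemma \ref{lem.perturb} gives
\begin{equation}\label{eq.special}
\big|\lambda(B/(K,z))-\lambda(B/(K,u_0))\big|\le\epsilon_q\quad\text{for every ideal }K\supseteq(J,w)B.
\end{equation}
The first identity shows that $2z\equiv\pm g^{1/2}$ modulo $P_i$. The ideal $(P_i,2)$ is open, so (L1) and Proposition \ref{prop.double} give $\lambda(B/(P_i,w^N,z))\ge\frac{1+m_d}2N-o(N)$. The two ideals $(P_i,w^N,z)$ contain $(J,w^N,z)$, and their sum contains the fixed open ideal $(P_1,w^r)$. Hence
\begin{equation}\label{eq.generic}
\lambda(B/(J,w^N,z))\ge(1+m_d)N-o(N).
\end{equation}

\emph{The multiplicity.} By Lemma \ref{lem.variable}, \eqref{eq.J}, \eqref{eq.special} and (L1),
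\[
\ep(R)=\lambda(B/(J,w,u_0))\ge\lambda(B/(J,w,z))-\epsilon_q\ge\frac1N\lambda(B/(J,w^N,z))-\epsilon_q .
\]
By \eqref{eq.generic}, $\ep(R)\ge1+m_d-\epsilon_q$.

\smallskip
\emph{The signature.} Let $\ol B=B/(J,w^N)$. Since $(J,u)=P_2$ and $uP_1\subseteq J$, Proposition \ref{prop.double} gives
\[
\lambda(\ol B)\le\lambda(B/(P_2,w^N))+\lambda(B/(P_1,w^N))=2N+O(1).
\]
So $\lambda(z\ol B)\le(1-m_d)N+o(N)$ by \eqref{eq.generic}. For $0\le i<N$ let $K_i=(J,w^{i+1})B:w^i$, which contains $(J,w)$. The module $zw^i\ol B/zw^{i+1}\ol B$ surjects onto $zw^i\cdot B/(J,w^{i+1})\cong z\cdot B/K_i$. By \eqref{eq.special},
\[
\lambda(z\cdot B/K_i)\ge\lambda(u_0\cdot B/K_i)-\epsilon_q=\lambda\big(u_0w^i\cdot B/(J,w^{i+1})\big)-\epsilon_q .
\]
We have $u_0w^i\notin(J,w^{i+1})$ in $T$, because $w$ is a nonzerodivisor on $T/J$ and $u_0\notin(J,w)$. By Proposition \ref{prop.length}(i) and Lemma \ref{lem.variable}, the last length is at least $\sg(R)$. Summing over $i$ gives
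\[
N(\sg(R)-\epsilon_q)\le\lambda(z\ol B)\le(1-m_d)N+o(N).
\]
Hence $\sg(R)\le1-m_d+\epsilon_q$. Letting $q\to\infty$ proves both inequalities. \qed

\section{The ordinary double point}\label{sec.odp}

We now prove Theorem B. Let $p$ be odd, $k=\ol{\mathbf F}_p$, $d\ge2$ and $n=\lceil d/2\rceil$. Put $g_i=y_{2i-1}y_{2i}$ for $i\le d/2$, and put $g_n=y_d^2$ if $d$ is odd. After a linear change of variables,
\[
R=R_{p,d}=W\llb y\rrb/(f-p^2),\qquad f=g_1+\dots+g_n .
\]
This is a non-regular domain, and $y$ is a system of parameters of multiplicity $2$. We use $\lambda$ on $B=R^+$, with $D=R$ and any Noether normalization. Fix compatible $p$-power roots of $p$ and of the $y_i$.

\subsection{Extracting roots}

We compare $R$ with $Q_{p,d}$ by extracting $p$-th roots of congruences in $R^+$. This is the technique used for plus-pure thresholds in \cite[\S2.2]{CPQST}. Here we also keep track of the first Witt vector carry
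\[
\Delta(X_1,\dots,X_n)=\frac{(X_1+\dots+X_n)^p-X_1^p-\dots-X_n^p}p\in\Z[X].
\]
Put $f_q=\sum_ig_i^{1/q}$ and $\delta_q=\Delta(g_1^{1/pq},\dots,g_n^{1/pq})$. Both are homogeneous of degree $2/q$ in the $y_i$.

\begin{lemma}\label{lem.root}
For every $q\ge p$ there is $u_q\in B$ with $f_q=p^{1/q}(u_qp^{1/q}+\delta_q)$.
\end{lemma}

\begin{proof}
Since $B$ is normal, $b^{q'}\in pB$ implies $b\in p^{1/q'}B$. We have $f_p^p=f+p\delta_1=p(p+\delta_1)$. So $f_p=p^{1/p}b$ with $b^p\equiv\delta_1\equiv\delta_p^p$ modulo $p$. Then $b-\delta_p\in p^{1/p}B$, which is the case $q=p$. For $q>p$, the $(q/p)$-th power of $f_q-p^{1/q}(u_p^{p/q}p^{1/q}+\delta_q)$ vanishes modulo $p$ by the first case. So this element lies in $p^{p/q}B\subseteq p^{2/q}B$.
\end{proof}

Let $B_{\ge s}$ be the ideal of those $b$ with $\nu(b)\ge s\min_i\nu(y_i)$ for every valuation $\nu$ which is nonnegative on $B$. Since $p^2=f$, we have $p\in B_{\ge1}$. Lemma \ref{lem.root} gives
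\begin{equation}\label{eq.binomial}
f_q^a=\sum_{i=0}^a\binom ai\,u_q^{a-i}\,\delta_q^i\,p^{(2a-i)/q},\qquad\text{with $i$-th term in }B_{\ge(2a+i)/q}.
\end{equation}
Let $\Gamma_q=k[y^{1/q}]/(y)$ and $\Gamma=\bigcup_q\Gamma_q$. This graded ring has its own normalized length $\li$, with $\li(\Gamma)=1$, and it maps to $\ol B=B/(p,y)$. Call a homogeneous $\theta\in\Gamma$ of degree $s$ an \emph{initial relation} if its image lies in $B_{\ge s'}\ol B$ for some $s'>s$.

\begin{lemma}\label{lem.initial}
If $\Theta\subseteq\Gamma$ is a finite set of initial relations, then $\ep(R)\le2\li(\Gamma/(\Theta))$.
\end{lemma}

\begin{proof}
Take $q'$ large and put $\fa=(y^{1/q'})B$. The ideal $B_{\ge s'}$ is integral over $\fa^{\lfloor q's'\rfloor}$. By (B2) we may therefore assume that each $\theta\in\Theta$ lies in $\Gamma_{q'}$ and maps into $\fa^{q'\deg\theta+1}\ol B$. Then the modules $\fa^i\ol B/\fa^{i+1}\ol B$ need at most $\dim_k\Gamma_{q'}/(\Theta)$ generators altogether. They are killed by $\fa$, and $\lambda(B/\fa)=2(q')^{-d}$ by Proposition \ref{prop.length}(i).
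\end{proof}

\subsection{Proof of Theorem B}

The lower bound is Theorem A.

\smallskip
\emph{The signature.} The ring $R$ is Gorenstein, and $b_t=p(y_1\cdots y_d)^{t-1}$ generates the socle of $R/(y^t)$, where $(y^t)=(y_1^t,\dots,y_d^t)$. So $I_\infty$ is the increasing union of the ideals $(y^t)R_\infty:b_t$ \cite[\S2.1]{CLMST}. By Proposition \ref{prop.length}, $\sg(R)=\lim_t\lambda(B/((y^t)B:b_t))$. By (B1), $(y^t)B:b_t=(y)B:p$. Hence
\[
\sg(R)=\lambda(B/(y))-\lambda(B/(y,p))=2-\ep(R).
\]

\emph{The upper bound.} Let $a=(q+1)/2$. In \eqref{eq.binomial} the term with $i=0$ is divisible by $p$, so $f_q^a$ is an initial relation. Put $\ell_i=\dim_k\Gamma_q/(f_q^i)$. Writing $Q_{p,d}=k\llb y,z\rrb/(z^2-f)$, we see that the $q$-th Frobenius power of its maximal ideal has colength $\ell_a+\ell_{a-1}$. Also $0\le\ell_a-\ell_{a-1}\le\ell_1=O(q^{d-1})$. Therefore
\begin{equation}\label{eq.limit}
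2\li(\Gamma/(f_q^a))=2\ell_a/q^d\longrightarrow\ehk(Q_{p,d}),
\end{equation}
and Lemma \ref{lem.initial} gives $\ep(R)\le\ehk(Q_{p,d})$.

\smallskip
\emph{An extra relation.} Now let $d\ge8$ and $j=(p+1)/2$. Put $\sigma_i=g_i^{1/p^2}$, and define
\[
\kappa=y_d^{1-j/p}\prod_{i<n}y_{2i}^{1-1/p},\quad c=pj\quad(d\text{ even});\qquad\quad
\kappa=\prod_{i<n}y_{2i}^{1-1/p},\quad c=\frac{p^2+1}2\quad(d\text{ odd}).
\]
The $k[\sigma]$-submodule of $\Gamma_{p^2}$ generated by $\kappa$ is a direct summand, since the remaining monomials span a complementary submodule. It is isomorphic to
\[
k[\sigma]/(\sigma_1^p,\dots,\sigma_{n-1}^p,\sigma_n^c).
\]
On it $f_p=f_{p^2}^p$ acts as $\sigma_n^p$. Since $c\le pj$, we get $\kappa f_p^j=0$ in $\Gamma$.

Apply \eqref{eq.binomial} with $q=p$ to $f_p^j$ and to $f_p^{j-1}$. In the first expansion the terms with $i=0,1$ are divisible by $p$. Comparing the leading terms that remain gives
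\[
u_pf_p^j\equiv\binom j2f_p^{j-1}\delta_p^2\quad\bmod\ pB+B_{\ge(2j+3)/p}.
\]
The right side has degree $(2j+2)/p$, and $\binom j2=(p^2-1)/8$ is prime to $p$. Multiplying by $\kappa$ shows that $\theta=\kappa f_p^{j-1}\delta_p^2$ is an initial relation.

We claim that $\theta$ is not divisible in $\Gamma_{p^2}$ by $\phi=f_{p^2}^{\,p(j-1)+1}$. Otherwise, working in the summand above and cancelling $\sigma_n^{p(j-1)}$, we would have
\[
\Delta(\sigma)^2\in\big(\sigma_1+\dots+\sigma_n,\ \sigma_1^p,\dots,\sigma_{n-1}^p,\ \sigma_n^{c-p(j-1)}\big)\subseteq k[\sigma].
\]
The last exponent is $p$ for even $d$, and it is positive for odd $d$, when $n\ge5$. Put $\Sigma=\sigma_1+\sigma_2+\sigma_3$, and substitute $\sigma_4=-\Sigma$ and $\sigma_i=0$ for $i>4$. We obtain $\Delta^2=0$ in $k[\sigma_1,\sigma_2,\sigma_3]/(\sigma_1^p,\sigma_2^p,\sigma_3^p)$. In the corresponding ring over $\Z$ we have $p\Delta=\Sigma^p$. So the coefficient of $\sigma_1^{p-1}\sigma_2^{p-1}\sigma_3^2$ in $\Delta^2$ is
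\[
\frac{(2p)!}{2\,p^2\,(p-1)!^2},
\]
which is prime to $p$. This contradiction proves the claim.

The ring $\Gamma$ is free over $\Gamma_{p^2}$, so the claim gives $\li(\theta\cdot\Gamma/(\phi))\ge p^{-2d}$. Since $(p(j-1)+1)/p^2\le1/2$, the element $\phi$ divides $f_q^a$ in $\Gamma$ for all $q\ge p^2$. Hence
\[
\li(\Gamma/(f_q^a,\theta))\le\li(\Gamma/(f_q^a))-p^{-2d}.
\]
Lemma \ref{lem.initial} and \eqref{eq.limit} now give $\ep(R)\le\ehk(Q_{p,d})-2p^{-2d}$. \qed

\section{Further questions}

Theorem B rules out $\ehk(Q_{p,d})$ as a lower bound in mixed characteristic, but it leaves a natural replacement. Our method does not reach it, because the double points that we produce have residue characteristic zero.

\begin{question}
Fix an odd prime $p$ and $d\ge4$. Does $R_{p,d}$ minimize $\ep$ among singular complete local domains of dimension $d$ and mixed characteristic $(0,p)$?
\end{question}

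\begin{question}
What is $\ep(R_{p,d})$? In particular, does it equal $\ehk(Q_{p,d})$ for $4\le d\le7$?
\end{question}

\end{document}
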